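\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tA}{\widetilde{A}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SN}{SN}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
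\DeclareMathOperator{\supp}{supp}

\title{Fluctuations of $p$-adic random matrix products via last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_1,A_2,\ldots\in\GL_n(\Q_p)$ be i.i.d.\ matrices whose singular numbers have finite variance. We prove that the singular numbers of $A_1\cdots A_k$, centered and divided by $\sqrt k$, always converge in law, as a process. We assume no invariance, no irreducibility and no gap between Lyapunov exponents. The limit is a Brownian last passage functional, whose allowed paths are read off from a finite-dimensional algebra attached to the law of $A_1$. We determine exactly when the limit is Gaussian. The results hold over every local field, including $\R$ and $\C$.
\end{abstract}

\textbf{Keywords:} $p$-adic random matrices, central limit theorem, reducible matrix products, last passage percolation

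\textbf{Mathematics Subject Classification (2020):} 60B15 (primary); 15B52, 60F17 (secondary)

\tableofcontents

\section{Introduction}

\subsection{Results.}
Since the work of Furstenberg and Kesten \cite{FK}, it has been known that products of i.i.d.\ matrices obey a law of large numbers under a moment condition alone. The central limit theorem, by contrast, has required assumptions on the structure of the law. This paper removes those assumptions.

Every $A\in\GL_n(\Q_p)$ lies in the double coset $\GL_n(\Z_p)\diag(p^{\lambda_1},\ldots,p^{\lambda_n})\GL_n(\Z_p)$ of a unique tuple of integers $\lambda_1\ge\dots\ge\lambda_n$. These are its \textbf{singular numbers}, written $\SN(A)$. Van Peski \cite{VP} found Gaussian fluctuations for the singular numbers of products of truncated Haar matrices. Shen \cite[Theorem 1.1]{Shen1} proved a central limit theorem for all i.i.d.\ products with a second moment whose law is invariant under multiplication by $\GL_n(\Z_p)$ on both sides. Our main theorem keeps only the moment condition. Throughout, Brownian motions are centered and may have any covariance, possibly degenerate.

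\begin{thm}\label{thm:padic}
Let $A_1,A_2,\ldots\in\GL_n(\Q_p)$ be i.i.d., with $\E\,\SN(A_1)_i^2<\infty$ for all $i$. Put $\lambda(k)=\SN(A_1\cdots A_k)$, and let $\bar\lambda\in\R^n$ be the almost sure limit of $\lambda(k)/k$.
\begin{enumerate}[left=0pt]
\item (Functional limit theorem) As $k\to\infty$, we have weak convergence in $D([0,1],\R^n)$,
$$\left(\frac{\lambda(\lfloor kt\rfloor)-kt\bar\lambda}{\sqrt k}\right)_{0\le t\le1}\Rightarrow (Z(t))_{0\le t\le 1},$$
where $Z$ is the continuous process given by \eqref{eq:Z} below.
\item (Gaussian case) If $\bar\lambda_{i-1}>\bar\lambda_i$, then $Z_i+\dots+Z_n$ is a Brownian motion. If the $\bar\lambda_i$ are all distinct, then $Z$ is a Brownian motion in $\R^n$.
\end{enumerate}
\end{thm}

The moment condition cannot be weakened. For scalar matrices $A_i=p^{\zeta_i}I$ it is necessary, by the converse of the classical central limit theorem.

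The limit need not be Gaussian, and the following heuristic explains its shape. If $A_i=\left(\begin{smallmatrix}a_i&b_i\\0&d_i\end{smallmatrix}\right)$, the upper right entry of $A_1\cdots A_k$ is
$$\sum_{s=1}^k a_1\cdots a_{s-1}\,b_s\,d_{s+1}\cdots d_k .$$
Suppose that $\log|a_i|$ and $\log|d_i|$ are centered, so that their partial sums rescale to Brownian motions $B_1,B_2$. The logarithm of the largest term is then about $\sqrt k\max_t\,(B_1(t)+B_2(1)-B_2(t))$, a last passage time. But the sum can be far smaller than its largest term. If $b_i=a_i-d_i$, it telescopes, and the norm of the product is governed by $\max(B_1(1),B_2(1))$. We show that, at scale $\sqrt k$, algebraic identities are the only source of cancellation.

To state this, let $F$ be any local field. Matrices act on row vectors. Each finite-dimensional space $V$ carries the maximum norm in some basis, and $\|\cdot\|_V$ denotes the operator norm. For $F=\Q_p$ we take logarithms in base $p$. Put $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$. Our only hypothesis is
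\begin{equation}\label{eq:moment}
A_1,A_2,\ldots\in\GL_n(F)\text{ are i.i.d.\quad and}\quad \E\,\ell(A_1)^2<\infty .
\end{equation}
For $F=\Q_p$ this is the hypothesis of Theorem \ref{thm:padic}.

Let $\Gamma$ be the closed semigroup generated by the identity and the support of $A_1$. Its Zariski closure $G\subset\GL_n(F)$ is a group. Let $H$ be the Zariski identity component of $G$, and put $\Gamma_H=\Gamma\cap H$. Let $T(k)$ be the last time $i\le k$ at which $A_1\cdots A_i\in H$, and put $\tA(k)=A_1\cdots A_{T(k)}$. If $G$ is connected, then $\tA(k)$ is just $A_1\cdots A_k$. A \textbf{representation} will always be nonzero and finite-dimensional over $F$, with matrix entries polynomial in the entries of $g$ and in $1/\det g$.

\begin{defi}\label{def:adm}
Let $V$ be a representation of $H$. Let $\cA=\cA_V$ be the linear span of the image of $H$ in $\End(V)$, and let $\cS(V)$ be the set of isomorphism classes of composition factors of $V$. Choose orthogonal idempotents $e_S\in\cA$, $S\in\cS(V)$, with sum $1$, such that $e_S$ acts as the identity on $S$ and as zero on the other factors. A word $(S_1,\ldots,S_q)$ in $\cS(V)$ is \textbf{admissible} if
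$$e_{S_1}\cA\, e_{S_2}\cA\cdots\cA\, e_{S_q}\ne0 .$$
Put $\gamma_S=\lim_k\frac1k\log\|\tA(k)\|_S$, an almost sure constant, and $\gamma_V=\max_{S\in\cS(V)}\gamma_S$. Call $S$ \textbf{dominant} if $\gamma_S=\gamma_V$. For a family of paths $f=(f_S)$, define the \textbf{last passage value}
\begin{equation}\label{eq:L}
\cL_Vf(t)=\sup\ \sum_{i=1}^q\bigl(f_{S_i}(t_i)-f_{S_i}(t_{i-1})\bigr).
\end{equation}
The supremum is over admissible words of dominant factors and times $0=t_0\le\dots\le t_q=t$.
\end{defi}

\begin{thm}\label{thm:main}
Assume \eqref{eq:moment}. For any finite family of representations $V$ of $H$, there is a Brownian motion $B=(B_S)$, indexed by their composition factors, such that, jointly over the family,
\begin{equation}\label{eq:main}
\left(\frac{\log\|\tA(\lfloor kt\rfloor)\|_V-kt\gamma_V}{\sqrt k}\right)_{0\le t\le1}\Rightarrow\bigl(\cL_VB(t)\bigr)_{0\le t\le 1}.
\end{equation}
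The left side changes by $o_{\PP}(1)$, uniformly in $t$, under each of the following replacements.
\begin{enumerate}[left=0pt]
\item $\|\tA(k)\|_V$ is replaced by $\|A_1\cdots A_k\|_V$, when $V$ is a representation of $G$.
\item $\|\tA(k)\|_V$ is replaced by $\|x\tA(k)\|$, for a vector $x$ with $x\cA_V=V$. If moreover $V$ is contained in a representation of $G$, one may use $\|xA_1\cdots A_k\|$.
\end{enumerate}
\end{thm}

The factors $S$ may themselves be included in the family. Since $\cL_SB=B_S$, this identifies $B$. For $g\in\GL_n(\Q_p)$, the sum of the last $j$ singular numbers is $-\log\|g\|_{\wedge^j\Q_p^n}$. So Theorem \ref{thm:main} gives part (1) of Theorem \ref{thm:padic}, with
\begin{equation}\label{eq:Z}
Z_{n-j+1}+\dots+Z_n=-\cL_{\wedge^j\Q_p^n}B,\qquad 1\le j\le n.
\end{equation}
In the same way, it gives the joint limit of all logarithmic singular values over $\R$ or $\C$. The next theorem says exactly how far Gaussian universality extends.

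\begin{thm}\label{thm:gauss}
Assume \eqref{eq:moment}. For a representation $V$ of $H$, the following are equivalent.
\begin{enumerate}[label=(\alph*),left=0pt]
\item $\cL_VB(1)$ is Gaussian, possibly constant.
\item $\E\,\cL_VB(1)=0$.
\item The processes $B_S$ coincide for all dominant $S\in\cS(V)$, and hence equal $\cL_VB$.
\item Every $g\in\Gamma_H$ has the same spectral radius on all dominant $S\in\cS(V)$.
\end{enumerate}
They hold for $V=\wedge^jF^n$ if $j=n$, or if the $j$th largest Lyapunov exponent exceeds the $(j+1)$st.
\end{thm}

The last assertion gives part (2) of Theorem \ref{thm:padic}. In Section \ref{sec:gauss} we recover Shen's theorem with its covariance. We also give a law on $\GL_n(\Q_p)$ for which $Z(1)$ is the spectrum of a GUE matrix.

We now compare these results with earlier work. Invariant laws correspond to isotropic walks on affine buildings, for which central limit theorems are proved in \cite{CW,Par}. Shen \cite{Shen2} treats invariant laws on all split reductive groups. Without invariance, the central limit theorem for strongly irreducible laws goes back to Le Page \cite{LP}. Benoist and Quint \cite{BQ} proved it under a second moment, and their martingale decomposition is the main outside input to our proof. They also note that for irreducible laws which are not strongly irreducible, a limit exists but may be non-Gaussian. See \cite{BQbook} for the theory of walks on reductive groups.

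For reducible laws, the formula for the top exponent as a maximum over diagonal blocks is due to Furstenberg--Kifer \cite{FKi} and Hennion \cite{Hen}. The closest fluctuation result that we know is the recent one of Barrientos and Malicet \cite{BM}, which builds on \cite{AG}. They prove a central limit theorem for the norm over $\R$, assuming an exponential moment and a simple top exponent. Theorems \ref{thm:main} and \ref{thm:gauss} give this conclusion under a second moment, and give a limit for every multiplicity. We do not recover their rates of convergence. Maxima of Brownian paths have appeared before for particular solvable groups, for example in \cite{Gri,CKW,BJ}. The analogue of Theorem \ref{thm:main} for the spectral radius is false \cite{Aoun}.

\begin{rmk}
Several tools are adapted from elsewhere. Chains of simple components joined through the radical are used by Giambruno and Zaicev \cite{GZ} to study polynomial identities. The minimal dimension argument in Lemma \ref{lem:nonconc} is modeled on Furstenberg's proof that stationary measures do not charge subspaces \cite{Fur}, and the compactness step after it also appears in \cite{Aoun}. The squaring of a tail bound in Proposition \ref{prop:irr} is Hoffmann-J{\o}rgensen's device \cite{HJ}. Inducing on a subgroup of finite index is standard \cite{BQbook}.
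\end{rmk}

\subsection{Plan of paper.}
Section \ref{sec:prelim} contains two deterministic estimates, an auxiliary walk on $H$, and the result of Benoist and Quint. Section \ref{sec:proof} turns the heuristic into Theorem \ref{thm:approx} and deduces Theorem \ref{thm:main}. Section \ref{sec:gauss} proves Theorem \ref{thm:gauss} and treats corners and examples.

\section{Preliminaries}\label{sec:prelim}

The letters $C,c$ denote positive constants which may change from line to line. We identify elements of $H$ with their images in $\cA_V$ when $V$ is clear. In any representation, $\log\|g^{\pm1}\|_V\le C(1+\ell(g))$.

\subsection{Admissible words.}
Fix a representation $V$ of $H$, of dimension $d$. The radical $J$ of $\cA=\cA_V$ consists of the elements acting as zero on every composition factor. We have $J^d=0$, and $\cA/J$ is the product of the simple algebras $\cA_S$, $S\in\cS(V)$. The $e_S$ exist because orthogonal idempotents lift modulo a nilpotent ideal. Two lifts of one idempotent are conjugate by a unit of $\cA$, so admissibility does not depend on the choice.

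One-letter words are admissible. Deleting a letter, or repeating a letter in place, preserves admissibility. If $S\ne S'$, then $e_S\cA e_{S'}\subset J$, so an admissible word changes letter fewer than $d$ times. We may therefore take $q\le d$ in \eqref{eq:L}. In particular, $\cL_V$ is $2d$-Lipschitz in the uniform norm and maps continuous paths to continuous paths.

\begin{lemma}\label{lem:upper}
For all $m\ge1$ and $g_1,\ldots,g_m\in H$,
$$\log\|g_1\cdots g_m\|_V\le C\bigl(1+\log m+\max_i\ell(g_i)\bigr)+\max\sum_{i=1}^q\log\|g_{a_{i-1}+1}\cdots g_{a_i}\|_{S_i}.$$
The last maximum is over admissible words of length $q\le d^2$ and integers $0=a_0\le\dots\le a_q=m$.
\end{lemma}

\begin{proof}
Insert $1=\sum_Se_S$ before, between and after the factors:
$$g_1\cdots g_m=\sum_{S(0),\ldots,S(m)}\ \prod_{i=1}^m e_{S(i-1)}\,g_i\,e_{S(i)}.$$
For a nonzero term, the word $(S(0),\ldots,S(m))$ is admissible and so changes letter fewer than $d$ times. Hence there are at most $(Cm)^d$ nonzero terms. Each consists of at most $d$ stretches $\prod_i e_Sg_ie_S$, separated by single factors $e_Sg_ie_{S'}$.

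Let $(V_l)$ be a decreasing composition series of $V$. Then $V_le_S/V_{l+1}e_S\cong(V_l/V_{l+1})e_S$ is either $S$ or $0$. So in a suitable basis of $Ve_S$, every $e_Sge_S$ is block triangular with at most $d$ diagonal blocks, each equal to the matrix of $g$ on $S$. Thus each block of a stretch is a sum of at most $(Cm)^d$ products. Each product consists of at most $d$ runs of diagonal blocks, separated by single off-diagonal blocks.

Altogether, $\|g_1\cdots g_m\|_V$ is bounded by a sum of at most $(Cm)^{d+d^2}$ terms. Up to a constant, each term is the product of the norms of $q\le d^2$ possibly empty runs, on factors forming an admissible word, and the norms of $q-1$ single matrices. Each single matrix contributes at most $C(1+\max_i\ell(g_i))$ to the logarithm. Finally, attach each single index $i$ to the run $Q$ that follows it, using $\|Q\|_S\le\|g_i^{-1}\|_S\|g_iQ\|_S$.
\end{proof}

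The next lemma is a converse in which we may insert bounded factors.

\begin{lemma}\label{lem:lower}
Let $(S_1,\ldots,S_q)$ be admissible. For all $Q_1,\ldots,Q_q\in\cA$,
$$\sup\bigl\{\|Q_1y_1Q_2\cdots y_{q-1}Q_q\|_V:\ y_i\in\cA,\ \|y_i\|_V\le1\bigr\}\ge c\prod_{i=1}^q\|Q_i\|_{S_i}.$$
\end{lemma}

\begin{proof}
Write $e_i=e_{S_i}$ and $J^0=\cA$. Choose $u_i\in J^{n_i}$, $0\le i\le q$, such that $u_0e_1u_1\cdots e_qu_q\neq0$ and $\sum_i n_i$ is as large as possible. Define a multilinear map on $\cA^q$ by
$$\Psi(z_1,\ldots,z_q)=u_0(e_1z_1e_1)u_1\cdots(e_qz_qe_q)u_q=u_0e_1u_1'\cdots e_qu_q',\qquad u_i'=e_iz_ie_iu_i\in J^{n_i}.$$
If some $z_i$ acts as zero on $S_i$, then $e_iz_ie_i\in J$ and $u_i'\in J^{n_i+1}$. By maximality, $\Psi(z_1,\ldots,z_q)=0$. Thus $\Psi$ factors through $\cA_{S_1}\times\dots\times\cA_{S_q}$, and $\Psi(1,\ldots,1)\ne0$.

Let $N(Q_1,\ldots,Q_q)$ be the maximum of $\|\Psi(b_1Q_1b_1',\ldots,b_qQ_qb_q')\|_V$ as the $b_i,b_i'$ range over a fixed basis of $\cA$. It depends only on the images $\bar Q_i\in\cA_{S_i}$. It is continuous, and absolutely homogeneous in each $\bar Q_i$. If $\bar Q_i\ne0$, the identity of the simple algebra $\cA_{S_i}$ is a linear combination of the elements $b\bar Q_ib'$. So $N>0$ when all $\bar Q_i\ne0$, and compactness gives $N\ge c\prod_i\|Q_i\|_{S_i}$. Each value of $\Psi$ occurring in $N$ has the form $y_0Q_1y_1\cdots Q_qy_q$, with the $y_i$ in a fixed finite set. This proves the lemma.
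\end{proof}

\subsection{An auxiliary walk.}
The cosets of $H$ are the irreducible components of $G$, and they are open and closed in $G$. So $\Gamma_H$ is Zariski dense in $H$, and the image of $A_1\cdots A_k$ in the finite group $G/H$ is an irreducible Markov chain. Let $0=T_0<T_1<\cdots$ be its visits to the identity. Then $T_1$ has exponential tails.

We run the product from visit to visit, but lazily. Let $\beta_m$ be the number of heads in the first $m$ tosses of an independent fair coin, and put
$$\tau_m=T_{\beta_m},\qquad\theta_m=\tau_m-\tau_{m-1},\qquad h_m=A_{\tau_{m-1}+1}\cdots A_{\tau_m},\qquad \xi_m=1+\theta_m+\sum_{\tau_{m-1}<i\le\tau_m}\ell(A_i).$$
The triples $(h_m,\theta_m,\xi_m)$ are i.i.d. Put $\bar\theta=\E\theta_1>0$ and $P(a,b)=h_{a+1}\cdots h_b$.

The law of $h_1$ has the form $\nu=\frac12(\delta_I+\nu')$. The closed semigroup generated by $\supp\nu$ is $\Gamma_H$, as one sees by cutting a word in the support of $A_1$ at its visits to $H$. The event $\{T_1\ge i\}$ is independent of $A_i$, so Minkowski's inequality gives
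$$\|\xi_1\|_{L^2}\le1+\|1+\ell(A_1)\|_{L^2}\sum_{i\ge1}\PP(T_1\ge i)^{1/2}<\infty .$$
Consequently,
\begin{equation}\label{eq:xi}
\max_{i\le m}\xi_i=o_{\PP}(\sqrt m).
\end{equation}
If $m(k)=\max\{m:\tau_m\le k\}$, then $\tA(k)=P(0,m(k))$ and $m(k)/k\to1/\bar\theta$ almost surely.

Laziness is needed for Lemma \ref{lem:nonconc}, which would fail for the powers of a deterministic diagonal matrix.

\subsection{Martingales for irreducible factors.}
A semigroup is \textbf{strongly irreducible} if it preserves no finite union of proper nonzero subspaces. We use the following result, which combines Lemma 4.13 of \cite{BQ} with the solution of the cohomological equation in \cite[Section 4.3, Proposition 4.9]{BQ}.

\begin{thm}[Benoist--Quint]\label{thm:BQ}
Let $E$ be a finite-dimensional space over a local field. Let $\eta$ be a probability measure on $\GL(E)$ with $\int\ell^2\,d\eta<\infty$, whose support generates a strongly irreducible semigroup $\Delta$. There are $r\ge1$ and a $\Delta$-subquotient $\hat E$ of $\wedge^rE$, on which $\Delta$ is strongly irreducible and proximal, such that
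$$\sup_{g\in\Delta}\bigl|\log\|g\|_{\hat E}-r\log\|g\|_E\bigr|<\infty .$$
Moreover, there are a continuous function $\psi$ on the projective space $\mathbb P(\hat E)$ and a constant $\alpha$ such that the cocycle
$$\sigma(g,x)=\frac1r\log\frac{\|xg\|}{\|x\|}+\psi(xg)-\psi(x)$$
satisfies $\int\sigma(g,x)\,d\eta(g)=\alpha$ for every $x\in\mathbb P(\hat E)$.
\end{thm}

Let $S$ be an irreducible representation of $H$. A finite union of subspaces preserved by $\Gamma_H$ is preserved by $H$. Since $H$ is connected, it then preserves each maximal member of the union. So $\Gamma_H$ is strongly irreducible on $S$, and Theorem \ref{thm:BQ} applies to $\nu$. We denote the resulting objects by $r_S,\hat S,\sigma_S,\alpha_S$. By Zariski density, $\hat S$ is an irreducible representation of $H$.

The law of large numbers for martingales, applied to a basis of $\hat S$, gives $\frac1m\log\|P(0,m)\|_S\to\alpha_S$ almost surely. Hence $\gamma_S=\alpha_S/\bar\theta$.

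Fix a finite set $\cS$ of irreducible representations containing all composition factors under consideration. Let $\pi$ be an ergodic $\nu$-stationary measure on the compact space $\prod_{S\in\cS}\mathbb P(\hat S)$. Let $x_0$ have law $\pi$, independently of everything else, and put $x_m=x_0P(0,m)$. Define
$$M_S(m)=\sum_{i=1}^m\bigl(\sigma_S(h_i,x_{i-1}^S)-\gamma_S\theta_i\bigr),\qquad M(t)=\bigl(M_S(\lfloor t\rfloor)\bigr)_{S\in\cS}.$$
This is a martingale with stationary ergodic increments, bounded by $C\xi_i$. By telescoping, with a deterministic error bound,
\begin{equation}\label{eq:tel}
M_S(b)-M_S(a)=\frac1{r_S}\log\frac{\|x_a^SP(a,b)\|}{\|x_a^S\|}-\gamma_S(\tau_b-\tau_a)+O(1).
\end{equation}
The invariance principle for stationary ergodic martingale differences \cite[Theorem 18.3]{Bil}, applied to linear combinations of the coordinates, gives
\begin{equation}\label{eq:FCLT}
M(m\,\cdot)/\sqrt m\Rightarrow W
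\end{equation}
on compact intervals. Here $W$ is a Brownian motion, and $W(1)$ has the covariance of $M(1)$. Let $\omega_m(\delta)$ be the maximum of $|M_S(b)-M_S(a)|$ over $S\in\cS$ and $0\le a\le b\le m$ with $b-a\le\delta m$. Then $\omega_m(1)=O_{\PP}(\sqrt m)$, and
\begin{equation}\label{eq:omega}
\lim_{\delta\to0}\limsup_{m\to\infty}\PP\bigl(\omega_m(\delta)>\varepsilon\sqrt m\bigr)=0\qquad\text{for all }\varepsilon>0.
\end{equation}

\section{Rigorous form of the heuristic and proof of the limit theorem}\label{sec:proof}

For a representation $V$ of $H$ and integers $0\le a\le b$, put
$$X_V(a,b)=\log\|P(a,b)\|_V-\gamma_V(\tau_b-\tau_a).$$
We have $X_V(a,a)=0$, $X_V(b-1,b)\le C\xi_b$, and the subadditivity relation
$$X_V(a,b)\le X_V(a,u)+X_V(u,b),\qquad a\le u\le b.$$
The following theorem is the precise form of the heuristic.

\begin{thm}\label{thm:approx}
For every representation $V$ of $H$ with $\cS(V)\subset\cS$,
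$$\max_{0\le b\le m}\bigl|X_V(0,b)-\cL_VM(b)\bigr|=o_{\PP}(\sqrt m).$$
If $x\cA_V=V$, the same holds with $\log\|xP(0,b)\|-\gamma_V\tau_b$ in place of $X_V(0,b)$.
\end{thm}

We first rule out accidental cancellation, then treat irreducible $V$, and then prove the general case.

\subsection{Non-concentration.}
Short pieces of the walk can play the role of the bounded factors in Lemma \ref{lem:lower}.

\begin{lemma}\label{lem:nonconc}
Fix $\cA=\cA_V$, a finite-dimensional normed space $E$, an integer $q\ge1$ and $\varepsilon>0$. There are $L\ge1$ and $c>0$ with the following property. If $Y_1,\ldots,Y_q$ are independent copies of $P(0,L)$, then every multilinear map $\Phi:\cA^q\to E$ satisfies
$$\PP\bigl(\|\Phi(Y_1,\ldots,Y_q)\|<c\|\Phi\|\bigr)\le\varepsilon .$$
\end{lemma}

\begin{proof}
For a subspace $U\subset\cA$, put $u_L(U)=\PP(P(0,L)\in U)$, and let $w_L(s)=\sup_{\dim U\le s}u_L(U)$. Since $u_{L+1}(U)=\E\,u_L(h_1^{-1}U)$, the sequence $w_L(s)$ decreases to a limit $w(s)$. Clearly $w(0)=0$. We claim that $w(s)=0$ for all $s<\dim\cA$.

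Suppose not, and take the least $s$ with $w:=w(s)>0$. Let $\cW_L$ be the set of subspaces $U$ with $\dim U\le s$ and $u_L(U)\ge w/2$. Distinct members meet in dimension less than $s$. If $\cW_L$ had $K=\lceil4/w\rceil$ members, Bonferroni's inequality would give
$$1\ge Kw/2-K^2w_L(s-1).$$
This is false for large $L$, so $|\cW_L|<K$ for large $L$.

Choose $U_L$ of dimension at most $s$ with $u_L(U_L)\to w$. Let $g$ have law $\tilde\nu=\sum_{i\ge0}2^{-i-1}\nu^{*i}$. The measure $\nu^{*L}$ is a binomial mixture of the powers of $\nu'$. So for each fixed $i$, the total variation distance between $\nu^{*(L+i)}$ and $\nu^{*L}$ tends to zero. It follows that $\E\,u_L(g^{-1}U_L)\to w$. On the other hand, $u_L(g^{-1}U_L)\le w_L(s)$, and $w_L(s)\to w$. Therefore
\begin{equation}\label{eq:trap}
\PP\bigl(g^{-1}U_L\in\cW_L\bigr)\to1.
\end{equation}

Each $U\in\cW_L$ has positive probability, so it contains an element $z_U$ of $H$. Let $\phi_L$ be a nonzero linear form on $\cA$ that vanishes on $U_L$, and put
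$$R_L(h)=\prod_{U\in\cW_L}\phi_L(hz_U),\qquad h\in H.$$
No factor vanishes identically, because $Hz_U=H$ spans $\cA$. As $H$ is irreducible, $R_L\ne0$. By \eqref{eq:trap}, $\tilde\nu(R_L=0)\to1$.

All the $R_L$ lie in one finite-dimensional space of functions on $H$, namely the restrictions of polynomials on $\cA$ of degree at most $K$. After multiplying by scalars and passing to a subsequence, we have $R_L\to R\ne0$ in this space. The set $\limsup_L\{R_L=0\}$ has $\tilde\nu$-measure one and is contained in $\{R=0\}$. So $R$ vanishes on $\supp\tilde\nu=\Gamma_H$, and hence on $H$. This contradiction proves the claim.

Now fix $L$ with $w_L(\dim\cA-1)<\varepsilon/q$. There is $c_0>0$ such that
\begin{equation}\label{eq:linear}
\PP\bigl(|\phi(Y_1)|<c_0\|\phi\|\bigr)\le\varepsilon/q\qquad\text{for all linear forms }\phi\text{ on }\cA.
\end{equation}
Otherwise there would be unit forms $\phi_i$ with $\PP(|\phi_i(Y_1)|<1/i)>\varepsilon/q$. A subsequential limit $\phi\neq0$ would then satisfy $\PP(\phi(Y_1)=0)\ge\varepsilon/q$, contrary to the choice of $L$.

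By taking coordinates in $E$, we may assume that $\Phi$ is scalar. Since all norms are equivalent, we may measure forms by their largest coefficient in a fixed basis of $\cA$. Let $\Phi(b_1,\ldots,b_q)$ be a largest coefficient, and apply \eqref{eq:linear} to $\Phi(\cdot,b_2,\ldots,b_q)$. Outside an event of probability $\varepsilon/q$, the $(q-1)$-linear form $\Phi(Y_1,\cdot)$ has norm at least $c_0\|\Phi\|$. Repeating this for $Y_2,\ldots,Y_q$ proves the lemma.
\end{proof}

\begin{cor}\label{cor:glue}
Let $V$ be a representation of $H$, and let $\varepsilon>0$.
\begin{enumerate}[left=0pt]
\item Let $\mathcal K$ be a compact set of vectors $x$ with $x\cA_V=V$. There are $L,C$ such that, for all $x\in\mathcal K$ and $m\ge L$, with probability at least $1-\varepsilon$,
$$\bigl|\log\|xP(0,m)\|-\log\|P(0,m)\|_V\bigr|\le C.$$
\item Let $(S_1,\ldots,S_q)$ be admissible. There are $L,C$ such that, for all deterministic times with $a_i-a_{i-1}\ge L$, with probability at least $1-\varepsilon$,
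$$\log\|P(a_0,a_q)\|_V\ge\sum_{i=1}^q\log\|P(a_{i-1},a_i)\|_{S_i}-C.$$
\end{enumerate}
\end{cor}

\begin{proof}
(1) The bound $\|xP(0,m)\|\le C\|P(0,m)\|_V$ is clear. For the other direction, write $P(0,m)=YQ$ with $Y=P(0,L)$. The linear map $y\mapsto xyQ$ on $\cA_V$ is nonzero whenever $Q\neq0$. By compactness, its norm is at least $c\|Q\|_V$, uniformly in $x\in\mathcal K$. Condition on $Q$ and apply Lemma \ref{lem:nonconc}. Then use $\|Q\|_V\ge\|P(0,m)\|_V/\|Y\|_V$, noting that the law of $Y$ does not depend on $m$.

(2) The case $q=1$ is deterministic, by Lemma \ref{lem:lower}. For $q\ge2$, put $Q_1=P(a_0,a_1)$, $Y_i=P(a_i,a_i+L)$ and $Q_{i+1}=P(a_i+L,a_{i+1})$. These matrices are independent, and
$$P(a_0,a_q)=Q_1Y_1Q_2\cdots Y_{q-1}Q_q.$$
Given the $Q_i$, this is a multilinear function of the $Y_i$. By Lemma \ref{lem:lower}, its norm is at least $c\prod_i\|Q_i\|_{S_i}$. Apply Lemma \ref{lem:nonconc}, and pass from $Q_{i+1}$ to $P(a_i,a_{i+1})$ as in (1).
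\end{proof}

\subsection{Irreducible representations.}
The optimal times in Lemma \ref{lem:upper} are not stopping times. We therefore need an estimate that is uniform in both endpoints. Below, the \textbf{$N$-grid} is the set $\{\lfloor im/N\rfloor:0\le i\le N\}$. For $m\ge N$, its gaps are at most $2m/N$.

\begin{prop}\label{prop:irr}
For every $S\in\cS$,
$$\max_{0\le a\le b\le m}\bigl|X_S(a,b)-(M_S(b)-M_S(a))\bigr|=o_{\PP}(\sqrt m).$$
\end{prop}

\begin{proof}
Write $X=X_S$. By \eqref{eq:tel} and Theorem \ref{thm:BQ}, we always have $X(a,b)\ge M_S(b)-M_S(a)-C$. It remains to prove the upper bound.

Fix $u\geq0$. For each vector $x$ in a basis of $\hat S$, the process
$$b\mapsto\sum_{u<i\le b}\bigl(\sigma_S(h_i,xP(u,i-1))-\gamma_S\theta_i\bigr)$$
is a martingale with increments bounded by $C\xi_i$. The quantity $X(u,b)$ exceeds the largest of these martingales by at most $C$. By Doob's inequality, for all $l\ge1$ and $y>0$,
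\begin{equation}\label{eq:doob}
\PP\Bigl(\max_{u\le b\le u+l}X(u,b)>y\Bigr)\le Cl/y^2 .
\end{equation}
The same bound holds for the backward maximum of $X(a,u)$ over $\max(u-l,0)\le a\le u$. To see this, apply Theorem \ref{thm:BQ} to the transposed matrices, which are also strongly irreducible and have the same growth rate $\alpha_S$.

Let $\Omega_y$ be the event that $X(b-1,b)\le y$ for all $1\le b\le m$. Suppose that $\Omega_y$ holds and that $X(u,b)>3y$ for some $b\le\min(u+l,m)$. Let $b_1$ be the first time at which $X(u,b_1)>y$. Subadditivity gives $X(u,b_1)\le2y$, and then $X(b_1,b)>y$. By the strong Markov property and \eqref{eq:doob}, all this has probability at most $(Cl/y^2)^2$. The backward maximum satisfies the same bound.

If $2^i\le b-a<2^{i+1}$, the interval $[a,b]$ contains a multiple $u$ of $2^i$, and $X(a,b)\le X(a,u)+X(u,b)$. When $2^i\le m$, there are at most $2m/2^i$ such multiples in $[0,m]$. So, for $0<\delta\le1$,
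$$\PP\Bigl(\max_{b\le m,\ b-a\le\delta m}X(a,b)>6y\Bigr)\le\PP(\Omega_y^c)+\sum_{2^i\le\delta m}\frac{4m}{2^i}\Bigl(\frac{C2^{i+1}}{y^2}\Bigr)^2\le\PP(\Omega_y^c)+\frac{C'\delta m^2}{y^4}.$$
Take $y=\varepsilon\sqrt m$. Then $\PP(\Omega_y^c)\to0$ by \eqref{eq:xi}, and hence
\begin{equation}\label{eq:modulus}
\lim_{\delta\to0}\limsup_{m\to\infty}\PP\Bigl(\max_{b\le m,\ b-a\le\delta m}X(a,b)>6\varepsilon\sqrt m\Bigr)=0.
\end{equation}

Now fix $N$, and let $a'\le b'$ be points of the $N$-grid. The line $x_{a'}^S$ is independent of $P(a',b')$, and every nonzero vector generates $\hat S$. So Corollary \ref{cor:glue}(1) for $\hat S$, together with \eqref{eq:tel}, gives
$$X(a',b')=M_S(b')-M_S(a')+O_{\PP}(1).$$
For a general interval $[a,b]$, let $a'$ and $b'$ be the first and last grid points in it, and use
$$X(a,b)\le X(a,a')+X(a',b')+X(b',b).$$
The two end pieces have length at most $2m/N$. So does any interval containing no grid point. On such intervals, \eqref{eq:modulus} bounds $X$ from above and \eqref{eq:omega} bounds the increments of $M_S$. Let $m\to\infty$ and then $N\to\infty$.
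\end{proof}

\subsection{General representations.}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $d=\dim V$. Write $\cL_VM(a,b)$ for the supremum \eqref{eq:L} taken over $a=t_0\le\dots\le t_q=b$.

\emph{Upper bound.} Combine Lemma \ref{lem:upper}, \eqref{eq:xi} and Proposition \ref{prop:irr}. Uniformly in $0\le a\le b\le m$, we obtain
\begin{equation}\label{eq:ub1}
X_V(a,b)\le\max\sum_{i=1}^q\Bigl(M_{S_i}(a_i)-M_{S_i}(a_{i-1})-(\gamma_V-\gamma_{S_i})(\tau_{a_i}-\tau_{a_{i-1}})\Bigr)+o_{\PP}(\sqrt m).
\end{equation}
The maximum is over admissible words of length at most $d^2$ and times $a=a_0\le\dots\le a_q=b$.

Let $S$ be non-dominant and $S'$ dominant, and put $D=M_S-M_{S'}$. Then
\begin{equation}\label{eq:nondom}
\max_{0\le a\le b\le m}\bigl(D(b)-D(a)-(\gamma_V-\gamma_S)(\tau_b-\tau_a)\bigr)=o_{\PP}(\sqrt m).
\end{equation}
Indeed, intervals of length at most $\delta m$ contribute at most $2\omega_m(\delta)$. With probability tending to one, all longer intervals satisfy $\tau_b-\tau_a\ge\delta\bar\theta m/2$ and therefore contribute negatively. Now use \eqref{eq:omega}.

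In \eqref{eq:ub1}, replace each non-dominant letter by the nearest dominant letter on its left, or on its right if there is none on the left. If the word has no dominant letter, replace all its letters by one fixed dominant factor. The new word is admissible. By \eqref{eq:nondom}, the sum decreases by at most $o_{\PP}(\sqrt m)$. Therefore, uniformly in $0\le a\le b\le m$,
\begin{equation}\label{eq:ub}
X_V(a,b)\le\cL_VM(a,b)+o_{\PP}(\sqrt m).
\end{equation}

\emph{Lower bound.} Fix $N$. Consider an admissible word of dominant factors with $q\le d$, and points $0=a_0\le\dots\le a_q=u$ of the $N$-grid. The number of such choices is bounded independently of $m$. Delete the letters whose intervals are empty. Corollary \ref{cor:glue}(2) and Proposition \ref{prop:irr} then give, simultaneously for all these choices,
\begin{equation}\label{eq:lbgrid}
X_V(0,u)\ge\sum_{i=1}^q\bigl(M_{S_i}(a_i)-M_{S_i}(a_{i-1})\bigr)-o_{\PP}(\sqrt m).
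\end{equation}

Given $b\le m$, let $u$ be the first grid point with $u\ge b$. Take a word and integer times attaining $\cL_VM(b)$, and round each time up to the grid. This changes the sum by at most $2d\,\omega_m(2/N)$. By \eqref{eq:ub}, we also have $X_V(b,u)\le d\,\omega_m(2/N)+o_{\PP}(\sqrt m)$. Hence, uniformly in $b$,
$$X_V(0,b)\ge X_V(0,u)-X_V(b,u)\ge\cL_VM(b)-3d\,\omega_m(2/N)-o_{\PP}(\sqrt m).$$
Let $m\to\infty$ and then $N\to\infty$, using \eqref{eq:omega}.

\emph{Vectors.} Put $X^x(b)=\log\|xP(0,b)\|-\gamma_V\tau_b$. Then $X^x(b)\le X_V(0,b)+C$, which gives the upper bound. At grid points, $X^x(u)=X_V(0,u)+O_{\PP}(1)$ by Corollary \ref{cor:glue}(1). Since $X^x(b)\ge X^x(u)-X_V(b,u)$, the proof of the lower bound applies to $X^x$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both $k-T(k)$ and $\ell(A_{T(k)+1}\cdots A_k)$ are at most $\xi_{m(k)+1}$. Almost surely,
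$$\sup_{0\le t\le1}\bigl|m(\lfloor kt\rfloor)/k-t/\bar\theta\bigr|\to0.$$
Apply \eqref{eq:xi} and Theorem \ref{thm:approx} with $m=\lceil2k/\bar\theta\rceil$. Writing $M^{(k)}=M(k\,\cdot)/\sqrt k$, we obtain, uniformly in $t$,
$$\frac{\log\|\tA(\lfloor kt\rfloor)\|_V-kt\gamma_V}{\sqrt k}=\cL_VM^{(k)}\Bigl(\frac{m(\lfloor kt\rfloor)}k\Bigr)+o_{\PP}(1).$$
By \eqref{eq:FCLT} and the continuity properties of $\cL_V$, the right side converges weakly to $\cL_VW(t/\bar\theta)$, jointly in $V$. This equals $\cL_VB(t)$ for $B(t)=W(t/\bar\theta)$, which proves \eqref{eq:main}.

The passage to a vector $x$ is the last assertion of Theorem \ref{thm:approx}. In a representation of $G$, multiplying by $A_{T(k)+1}\cdots A_k$ changes the logarithm of a norm by at most $C\xi_{m(k)+1}$. By \eqref{eq:xi}, this gives the remaining replacements.
\end{proof}

\section{Gaussian limits, corners and examples}\label{sec:gauss}

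\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Put $Y=\cL_VB(1)$, an integrable random variable. One-letter words are admissible, so $Y\ge B_S(1)$ for every dominant $S$. This shows that (b) implies (c). It is clear that (c) implies (a) and (b). Below, $S$ and $S'$ are dominant.

\emph{(a) implies (c).} Suppose that a Gaussian variable is almost surely at least another Gaussian variable. Comparing their upper tails, and then their lower tails, shows that they have equal variance. So $B_S(1)$, $B_{S'}(1)$ and their average all have the variance of $Y$. By the parallelogram law, $B_S(1)-B_{S'}(1)$ has variance zero.

\emph{(c) implies (d).} If $B_S=B_{S'}$, then $M_S(1)=M_{S'}(1)$ almost surely. As $\gamma_S=\gamma_{S'}$, continuity gives $\sigma_S(g,x^S)=\sigma_{S'}(g,x^{S'})$ on $\supp\nu\times\supp\pi$. The set $\supp\pi$ is $\Gamma_H$-invariant, so the cocycle relation extends this identity to $\Gamma_H\times\supp\pi$. The projection of $\supp\pi$ to $\mathbb P(\hat S)$ is invariant, so it spans $\hat S$. Letting $x^S$ run through a basis chosen from it, we find
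$$\log\|g\|_S\le\log\|g\|_{S'}+C\qquad\text{for all }g\in\Gamma_H.$$
Apply this to the powers of $g$, and then exchange $S$ and $S'$.

\emph{(d) implies (c).} Write $\rho_S$ for the spectral radius on $S$. Choose a finite set $\mathcal F\subset\Gamma_H$ that spans $\cA_S$. Over a suitable finite extension of $F$, the module $S$ has an absolutely irreducible subquotient $S_0$. Let $\chi$ be the trace on $S_0$, so that $|\chi(a)|\le C\rho_S(a)$.

Suppose that $a\in\cA_S$ satisfies $\chi(fa)=0$ for all $f\in\mathcal F$. By Burnside's theorem, $a$ acts as zero on $S_0$. Since $\cA_S$ is simple, $a=0$. Thus $\max_{f\in\mathcal F}|\chi(fa)|$ is a norm on $\cA_S$. For $g\in\Gamma_H$, it follows that
$$\|g\|_S\le C\max_{f\in\mathcal F}\rho_S(fg)=C\max_{f\in\mathcal F}\rho_{S'}(fg)\le C'\|g\|_{S'}.$$
By symmetry, $X_S-X_{S'}$ is bounded. Proposition \ref{prop:irr} and \eqref{eq:FCLT} now give $B_S=B_{S'}$.

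Finally, let $V=\wedge^jF^n$, and let $\gamma_1\ge\dots\ge\gamma_n$ be the Lyapunov exponents. For $j=n$ there is only one factor. Suppose that $j<n$ and that there are two distinct dominant factors $S,S'$. Use a basis of $V$ adapted to a composition series. The product of an entry in the diagonal block of $S$ and an entry in the diagonal block of $S'$ is a $2\times2$ minor. So $\|g\|_{\wedge^2V}\ge c\|g\|_S\|g\|_{S'}$ on $H$. The growth rate of $\|\tA(k)\|_{\wedge^2V}$ is $2\gamma_V-(\gamma_j-\gamma_{j+1})$, and we have just shown that it is at least $2\gamma_V$. Hence $\gamma_j=\gamma_{j+1}$. When there is a gap, the dominant factor is therefore unique and (c) holds.
\end{proof}

\begin{example}[Corners]
Let $F=\Q_p$. Following \cite{Shen1}, write $g^{(i)}$ for the matrix formed by the last $n-i+1$ rows of $g$, and $|\SN(g^{(i)})|$ for the sum of its singular numbers. If $v_1,\ldots,v_n$ is the standard basis, then
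$$|\SN(g^{(i)})|=-\log\|(v_i\wedge\dots\wedge v_n)g\|.$$
Apply Theorem \ref{thm:main} to the representations of $H$ generated by these vectors. It shows that the corner weights $|\SN((A_1\cdots A_k)^{(i)})|$ have a joint functional limit under \eqref{eq:moment} alone.

Now assume, as in \cite[Theorem 1.1]{Shen1}, that the law of $A_1$ is $\GL_n(\Z_p)$-invariant and that each $|\SN(A_1^{(i)})|$ has a second moment. All rows of $A_1$ have the same law, so $\log\|A_1\|$ is square integrable. So is $\log|\det A_1|$, and Cramer's rule gives \eqref{eq:moment}. The support of $A_1$ is open, so $H=\GL_n(\Q_p)$. Each $\wedge^j\Q_p^n$ is then irreducible. Hence $Z$ is a Brownian motion, and the corner weights have the same limit as the sums $\lambda_i(k)+\dots+\lambda_n(k)$.

To find the covariance, write $A_1\cdots A_k=bu$ with $b$ upper triangular and $u\in\GL_n(\Z_p)$. Then
$$|\SN((A_1\cdots A_{k+1})^{(i)})|=|\SN((A_1\cdots A_k)^{(i)})|+|\SN((uA_{k+1})^{(i)})|.$$
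Given the past, $uA_{k+1}$ has the law of $A_1$. So the corner weights form a random walk, and $(Z_i(1)+\dots+Z_n(1))_i$ has the covariance of $(|\SN(A_1^{(i)})|)_i$. This is Shen's central limit theorem.
\end{example}

\begin{example}[GUE]
Let $A_1\in\GL_n(\Q_p)$ be upper triangular with independent entries. Each diagonal entry is $p^{\pm1}$, with a fair sign, times a Haar distributed unit. The entries above the diagonal are Haar distributed on $\Z_p$. Then $H$ is the group of invertible upper triangular matrices and $\bar\lambda=0$.

The composition factors of $\wedge^j\Q_p^n$ are distinct characters, indexed by the $j$-element subsets $I\subset\{1,\ldots,n\}$. All are dominant, and $B_I=\sum_{i\in I}B_i$ for independent standard Brownian motions $B_1,\ldots,B_n$. We may take $e_I$ to be the coordinate projection, which has rank one. The minor with rows $I$ and columns $I'$ is not identically zero on $H$ exactly when $I\le I'$, comparing the sorted elements one by one. So the admissible words are the weakly increasing ones.

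Thus $\cL_{\wedge^j\Q_p^n}B(1)$ is the Brownian last passage value of $j$ disjoint paths through $n$ levels. These values are jointly distributed as the sums of the $j$ largest eigenvalues of an $n\times n$ GUE matrix with diagonal variance one; see \cite{Bar,GTW} for $j=1$ and \cite{OY,BGH} in general. Hence $\lambda(k)/\sqrt k$ converges in law to the ordered GUE spectrum.

If the entries above the diagonal are set to zero, only constant words are admissible. The limit is then the ordered list of $n$ independent standard Gaussians. So the diagonal blocks alone do not determine the limit.
\end{example}

\begin{rmk}
The singular numbers of an element of $\GSp_{2n}(\Q_p)$ are those it has in $\GL_{2n}(\Q_p)$. So Theorem \ref{thm:padic} also removes the invariance hypothesis in the symplectic setting of \cite{Shen1}. For any connected reductive group, the Cartan projection is, up to bounded error, a linear function of the logarithmic norms in finitely many representations \cite{BQbook}. Theorem \ref{thm:main} therefore gives its functional limit for every law with a second moment.
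\end{rmk}

We close with two questions that our method leaves open.
\begin{enumerate}[left=0pt]
\item Lemma \ref{lem:nonconc} is proved by compactness and gives no rate. What is the rate of convergence in \eqref{eq:main} under an exponential moment, when there are several dominant factors?
\item For heavy-tailed laws, stable limits are studied in \cite{Pen}. In the reducible case, a single large off-diagonal entry can then contribute at leading order. What replaces $\cL_V$?
\end{enumerate}

\end{document}
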